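\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{subsection}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Zp}{\mathbb{Z}_p}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Res}{\mathrm{Res}}
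\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dem}{\emph{Proof : }}
\newcommand{\fin}{$\Box$}

\begin{document}

\title[Artin-Schreier Twists of Elliptic Curves]
{Non-Vanishing of Artin-Schreier Twists of Elliptic Curves\\
via Zeros of $p$-adic Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Fq$ be a fixed finite field of characteristic $p\geq 13$. Let $E$ be a
non-isotrivial elliptic curve over $\Fq(t)$ which is semistable at the finite
places and not potentially supersingular at infinity. We prove that, for
$100\%$ of the polynomials $f$, the central value of the $L$-function of $E$
twisted by the character of $z^p-z=f(t)$ is non zero. Hence the rank of $E$
grows in $0\%$ of these extensions. The same holds for characters of any fixed
order $p^n$, and, under a numerical condition on the bad fibers, for all
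$p\geq 5$. The proof has two parts. The first is an anti-concentration theorem
for $p$-adic measures on elementary abelian $p$-groups, whose hypothesis
concerns only the reduction of the measure. The second is an explicit
$p$-descent, which verifies this hypothesis for the Fitting ideal of a Selmer
group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsubsection{}\label{questions}
Let $K=\Fq(t)$ have characteristic $p>2$, and let $E/K$ be a non-isotrivial
elliptic curve. A polynomial $f\in\Fq[t]$ defines an extension $K_f=K(z)$,
$z^p-z=f$, and a character $\chi_f$ of order dividing $p$, ramified only at
$\infty$. We keep $q$ fixed and let the degree of $f$ grow. This paper is
concerned with three questions:
\begin{enumerate}
\item Is $L(E,\chi_f,1)\neq 0$ for a set of polynomials $f$ of density one?
\item Do $E(K_f)$ and $E(K)$ have the same rank for a set of density one?
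\item Let $G$ be a large elementary abelian $p$-group, and let
$\mu\in\Zp[G]$. Can one see from $\mu\bmod p$ alone that almost no character
of $G$ kills $\mu$?
\end{enumerate}
The third question is the tool for the first two.

\subsubsection{\textbf{Twists of fixed order}}
A twist of odd prime order is not self-dual, so no root number forces its
central value to vanish, and vanishing is expected to be rare. Over
$\mathbb{Q}$ this expectation was made precise by David, Fearnley and
Kisilevsky \cite{DFK}. Its algebraic side is the diophantine stability of Mazur
and Rubin \cite{MR}. Twists of order prime to $p$ over $\Fq(t)$ are studied in
\cite{CDLL}. Ranks in Artin-Schreier extensions are studied by Pries and Ulmer
\cite{PU}, who show that they can be arbitrarily large. For trivial
coefficients, the statistics of the zeros in the polynomial family, with $q$
fixed, are the subject of \cite{En} and \cite{EP}.

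Density one theorems for twists of fixed order were obtained by Smith
\cite{Sm} over number fields. His method varies the prime factors of a
conductor which has many of them. In our family there is a single ramified
place, and the order of the twist is the characteristic, so that method does
not apply. We know of no non-isotrivial curve for which question $(1)$ or $(2)$
had been answered.

\subsubsection{\textbf{Measures}}
Kriz and Nordentoft \cite{KN} introduced the idea of studying twists of fixed
order through a $p$-adic measure on an infinite product of finite cyclic
$p$-groups. They prove a structure theorem for the zeros of such a measure
(\cite[Th.~2.7]{KN}, see also \cite{FN}). For a group of bounded exponent it
gives non-vanishing for a \emph{positive proportion} of the characters. More is
not true in general, since $[g]-[1]$ is killed by one character in $p$.

We show that linear conditions, as in this example, are the only obstruction
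visible modulo $p$: \emph{if one moment of $\mu\bmod p$ vanishes on no subspace
of small codimension, then almost no character kills $\mu$} (cf. Theorem
\ref{zeros}). This is a $p$-adic relative of the polynomial Littlewood-Offord
inequalities of \cite{CTV} and \cite{RV}. Our functions do not have bounded
degree. Instead their differences become more and more divisible by $p$. The use
of Ramsey's theorem to make a polynomial symmetric on subcubes is taken from
Alon and Beigel \cite{AB}.

\subsubsection{}
We apply this to an element of the Fitting ideal of a Selmer group. Only its
reduction modulo $p$ matters, so a first $p$-descent is enough. We write this
descent with logarithmic differentials, following Voloch \cite{Vo} and Ulmer
\cite{Ul}. The relations of the Selmer group are then given, to first order, by
a height pairing of the type considered by Mazur and Tate \cite{MT1},
\cite{MT2}. This pairing is the residue at $\infty$ of an algebraic
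differential, and a monodromy argument shows that it can be prescribed almost at
will.

In this way \emph{we answer questions $(1)$ and $(2)$ affirmatively, and their
analogues for characters of order $p^n$, for every curve satisfying Hypothesis
\ref{hyp}} (cf. Theorem \ref{main}). For $p\geq 13$ this includes all
non-isotrivial curves which are semistable at the finite places and not
potentially supersingular at $\infty$. We do not treat the curves excluded by
that hypothesis, and we obtain no useful rate of convergence (cf. Remark
\ref{limits}).

\subsubsection{\textbf{Organization of the paper}}
Section \ref{s:not} fixes the notations. Section \ref{s:meas}, which does not
involve elliptic curves, answers question $(3)$. Section \ref{s:desc} sets up
the descent. The main theorem is stated in \ref{summary} and proved in
\ref{proofs}. Section \ref{s:app} gives the consequences for Mordell-Weil
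groups.

\section{\textbf{Definitions and Notations}}\label{s:not}

\subsection{General notations}
We fix a prime $p$ and an integer $n\geq 1$. Let $\O:=\Zp[\mu_{p^n}]$, with
maximal ideal $\m$ and residue field $\Fp$. Let $\zeta\in\O$ be a primitive
$p$-th root of $1$, and put $\pi:=\zeta-1$. The valuation $\val$ of
$\overline{\mathbb{Q}}_p$ is normalized by $\val(\pi)=1$. Thus $\val(p)=p-1$
and $\val(j!)\leq j$. We fix an identification of the $p$-power roots of $1$ in
$\overline{\mathbb{Q}}_p$ and in $\mathbb{C}$.

For a field $F$, we write $F^s$ for a separable closure and
$G_F:=\mathrm{Gal}(F^s/F)$. For each place $v$ of $K=\Fq(t)$ we fix an
embedding $K^s\subset K_v^s$, and put $G_v:=G_{K_v}\subset G_K$.

\subsection{Measures and moments}\label{moments}
Let $W$ be a finite $\Fp$-vector space, and let $G:=\mathrm{Hom}(W,\Fp)$. For
$\mu=\sum_g\mu_g[g]\in\O[G]$ and $h\in W$ we put
$\widehat\mu(h):=\sum_g\mu_g\zeta^{g(h)}$. The \emph{$k$-th moment} of $\mu$ is
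the symmetric $k$-linear form
\begin{equation}
M_k(h_1,\ldots,h_k):=\sum_g\overline{\mu}_g\,g(h_1)\cdots g(h_k)\in\Fp .
\end{equation}
It depends only on the reduction $\overline\mu\in\Fp[G]$. If $I$ is the
augmentation ideal of $\Fp[G]$, then $\overline\mu\in I^{k+1}$ if and only if
$M_0=\cdots=M_k=0$. Restricting to a subspace of $W$ amounts to taking the image
of $\mu$ in the corresponding quotient of $G$.

Write $\Delta_a\Phi(x):=\Phi(x+a)-\Phi(x)$. Since
$\zeta^a-1\equiv a\pi\pmod{\pi^2}$, we have, for all $h$,
\begin{equation}\label{differences}
\Delta_{h_1}\cdots\Delta_{h_j}\widehat\mu(h)\equiv
\pi^jM_j(h_1,\ldots,h_j)\pmod{\pi^j\m}.
\end{equation}

The dual of a module over a commutative group ring is endowed with the
transposed action. We write $\Fitt$ for the initial Fitting ideal.

\subsection{Differentials}\label{cartier}
Let $F$ be a separable algebraic extension of $K$ or of some $K_v$. The Cartier
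operator $\C$ on $\Omega_F=F\,dt$ is additive and satisfies
$\C(a^p\omega)=a\,\C\omega$. Its fixed points are the logarithmic forms $du/u$
(cf. \cite{Se}).

If $F$ is a local field, then $\Res(\C\omega)=(\Res\,\omega)^{1/p}$. We denote
by $\inv(\omega)\in\Fp$ the absolute trace of $\Res\,\omega$. The kernel of
$\inv$ is $(1-\C)\Omega_F$, and $\inv$ is compatible with the trace of
differentials. The invariants of a differential of a global field have sum zero.

If $z^p-z=h$ and $\C\omega=\omega$, then $\C(z\omega)=z\omega-\C(h\omega)$, that
is
\begin{equation}\label{zomega}
(1-\C)(z\omega)=\C(h\omega).
\end{equation}

\subsection{Notations in Artin-Schreier theory}\label{AS}
For $f\in\Fq[t]$ and $z^p-z=f$, we set $\chi_f(\sigma):=\zeta^{\sigma z-z}$.
Let
\[
\PP:=\bigoplus_{i\geq 1,\;p\nmid i}\Fq\, t^i ,
\]
regarded as a vector space over $\Fp$. A finite subspace $W\subset\PP$ defines
an extension $K_W/K$, with group $G_W=\mathrm{Hom}(W,\Fp)$. It is unramified at
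the finite places and totally ramified at $\infty$. By the Deuring-Shafarevich
formula \cite{Su} its $p$-rank is $0$. Hence $\C$ is nilpotent, and $1-\C$ is
bijective, on the everywhere regular differentials of $K_W$.

\section{\textbf{Zeros of measures on elementary abelian groups}}\label{s:meas}

In this section $p$ is any prime.

\begin{theorem}\label{zeros}
Let $k\geq 0$ and $\varepsilon>0$. There exists $r=r(p,n,k,\varepsilon)$ with
the following property. Let $W$ be a finite $\Fp$-vector space with dual $G$,
and let $\mu\in\O[G]$. Suppose that the moment $M_k$ of $\mu$ does not vanish
identically on any subspace of $W$ of codimension $\leq r$. Then
\[
\#\{h\in W\;|\;\widehat\mu(h)=0\}\leq\varepsilon\cdot\#W .
\]
\end{theorem}

By \eqref{differences}, each difference gains a factor $\pi$. This is just too
little for a series $\sum_jb_j\binom{X}{j}$ to be analytic on the closed unit
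disk. We first treat the case in which each difference gains $\pi^2$, and then
reduce to it.

\subsection{Functions on the cube}

\begin{definition}
A function $\phi:\{0,1\}^N\to\O$, written as
$\phi(y)=\sum_{S}\phi_S\prod_{i\in S}y_i$, is \emph{steep} if
$\phi_S\in\pi^{2|S|}\O$ for all $S\subseteq\{1,\ldots,N\}$. Let $y^i$ be $y$
with its $i$-th coordinate changed. For $m\geq c\geq 1$, we denote by
$e_{c,m}(\phi)$ the probability, for uniform $y$ and $i$, that
\[
\val\,\phi(y)\geq m\qquad\textrm{and}\qquad\val\,\phi(y^i)<c .
\]
\end{definition}

\begin{lemma}\label{cube}
Let $a,c\geq 1$ be integers, and let $m:=c+ac(p-1)$. Then
\[
\limsup_{N\to\infty}\;\sup_{\phi\;\mathrm{steep}}e_{c,m}(\phi)\leq c\,p^{-a}.
\]
\end{lemma}
\dem Say that a steep function has \emph{type $J$} if, for $|S|>J$, the class
of $\phi_S$ modulo $\pi^m$ depends only on $|S|$. Every steep function has type
$m$. We prove the bound for functions of type $J$, by induction on $J$.

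Let $J=0$. Then $\phi(y)\equiv Q(|y|)\pmod{\pi^m}$, where $|y|=\sum y_i$ and
$Q(X)=\sum_jb_j\binom{X}{j}$, with $b_j\in\pi^{2j}\O$. Since $\val(j!)\leq j$,
the coefficient of $X^l$ in $Q$ lies in $\pi^l\O$. Let $\gamma$ be the least
valuation of a coefficient of $Q$. If $\gamma\geq c$, then $e_{c,m}(\phi)=0$.
Otherwise the Newton polygon shows that $Q$ has $d\leq\gamma<c$ roots
$x_1,\ldots,x_d$ in the closed unit disk, and that
\[
\val\,Q(x)=\gamma+\sum_{l=1}^d\val(x-x_l),\qquad x\in\mathbb{Z}.
\]
If $\val\,Q(x)\geq m$, then $\val(x-x_l)>a(p-1)$ for some $l$. Such integers $x$
lie in fewer than $c$ classes modulo $p^a$. As $N\to\infty$, the number $|y|$
becomes equidistributed modulo $p^a$, and the bound follows.

Let $J\geq 1$, and fix $N'$. By repeated use of Ramsey's theorem, all the
indices, except for a number bounded independently of $N$ and $\phi$, can be
divided into sets $B$ of size $N'$ such that $\phi_S\bmod\pi^m$ is constant on
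the $J$-element subsets of each $B$. Fix $B$, and fix the coordinates outside
$B$. Let $U$ be the set of those equal to $1$. The resulting function on
$\{0,1\}^B$ has coefficients $\sum_{S'\subseteq U}\phi_{S\cup S'}$. It is
therefore steep, of type $J-1$. Up to an error which tends to $0$ as
$N\to\infty$, the number $e_{c,m}(\phi)$ is the average of $e_{c,m}$ over these
functions. We conclude by letting $N'\to\infty$. \fin

\subsection{Frames}
Let $k\geq 1$, and let $M$ be a symmetric $k$-linear form on $W$.

\begin{definition}\label{frame}
A \emph{frame of length $N$} is a family $a_{ij}\in W$, $1\leq i\leq N$,
$1\leq j\leq k$, such that
\begin{enumerate}
\item $M(a_{i1},\ldots,a_{ik})\neq 0$, for all $i$;
\item $M(a_{i_1j_1},\ldots,a_{i_kj_k})=0$, whenever the largest of
$i_1,\ldots,i_k$ occurs exactly once.
\end{enumerate}
\end{definition}

\begin{lemma}\label{frames exist}
If $M$ does not vanish identically on any subspace of codimension
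$\leq(kN)^{k-1}$, then there exists a frame of length $N$.
\end{lemma}
\dem Suppose the first $i-1$ rows have been chosen. Consider the linear forms
$M(b_1,\ldots,b_{k-1},-)$, where the $b_l$ run through the vectors already
chosen. Their common kernel has codimension $\leq(kN)^{k-1}$. We choose in it a
row satisfying $(1)$. \fin

\begin{lemma}\label{merge}
Let $(a_{ij})$ be a frame, and consider indices
\[
i(1,0)<\cdots<i(1,k)<i(2,0)<\cdots<i(2,k)<\cdots<i(N',k).
\]
Then the vectors $a'_{sj}:=a_{i(s,0),j}-a_{i(s,j),j}$ form a frame of length
$N'$.
\end{lemma}
\dem Expand $M(a'_{s1},\ldots,a'_{sk})$. In every term other than the one
containing only the row $i(s,0)$, the largest row index is some $i(s,j)$, with
$j\geq 1$, and it occurs once. This gives $(1)$. In the situation of $(2)$,
every term of the expansion has a largest row index which occurs once. \fin

\subsection{Proof of Theorem \ref{zeros}}
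If $k=0$, all the values of $\widehat\mu$ are units. Let $k\geq 1$, and take
frames with respect to $M=M_k$.

\subsubsection{}
Put $\eta:=2^{-k-1}\varepsilon$. By Lemma \ref{cube} we can choose integers
\[
k+1=c_0<c_1<\cdots<c_k=:m
\]
and $N_0$, such that $e_{c_{l-1},c_l}(\phi)\leq\eta$ for $1\leq l\leq k$ and for
all steep $\phi$ on $\{0,1\}^{N_0}$.

Let $Z_N:=\Zp^{N\times k}$, with its basis $e_{ij}$ and its Haar probability.
The \emph{support} of a vector is the set of its non zero rows. We call a
function $Z_N\to\O$
\begin{itemize}
\item[-] \emph{regular}, if all its differences of order $l$ take values in
$\pi^l\O$, for all $l$;
\item[-] \emph{steep}, if its differences along $l$ vectors with pairwise
disjoint supports take values in $\pi^{2l}\O$, for all $l$.
\end{itemize}
For a multi-index $\alpha$, put $\binom{x}{\alpha}:=
\prod\binom{x_{ij}}{\alpha_{ij}}$. If $b\in\pi^{|\alpha|}\O$, then
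$b\binom{x}{\alpha}$ is regular. If moreover no row of $\alpha$ has sum $1$, it
is also steep. Indeed $\alpha$ then has at most $|\alpha|/2$ non zero rows, so a
difference along $l$ vectors with disjoint supports vanishes unless
$2l\leq|\alpha|$.

To $h\in W$ and a frame of length $N$ we attach the function
\[
\Phi(x):=\widehat\mu\Bigl(h+\sum x_{ij}a_{ij}\Bigr),\qquad x\in Z_N .
\]
We shall prove the following assertion for all $J\geq 0$.

\smallskip
$(A_J)$ \emph{There exists $N_J$, depending only on $p,n,k,\varepsilon,J$, with
this property. If the frame has length $N_J$, and if
$\Phi\equiv\Psi+R\pmod{\pi^m}$, where $\Psi$ is steep and $R$ is a regular
polynomial of degree $\leq J$, then $\{\Phi=0\}$ has measure
$\leq\varepsilon$.}
\smallskip

This implies the theorem. By \eqref{differences}, every $\Phi$ is regular, so
its Mahler expansion is congruent modulo $\pi^m$ to a regular polynomial of
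degree $\leq m$. Take $r:=(kN_m)^{k-1}$, choose a frame by Lemma
\ref{frames exist}, apply $(A_m)$ with $\Psi=0$, and average over $h$.

\subsubsection{\textbf{Proof of $(A_0)$}}
Here $\Phi$ is congruent modulo $\pi^m$ to a steep function. For fixed $x$ and
$j$, the function $y\mapsto\Phi(x+\sum_iy_ie_{ij})$ is then congruent to a steep
function on the cube. Average its $e_{c_{l-1},c_l}$ over $x$, and keep only the
pairs $(y,i)$ with $y_i=0$. We obtain, for uniform $x$ and $i$,
\begin{equation}\label{one step}
\mathrm{Prob}\bigl(\val\,\Phi(x)\geq c_l\;,\;
\val\,\Phi(x+e_{ij})<c_{l-1}\bigr)\leq 2\eta .
\end{equation}
For $S\subseteq\{1,\ldots,k\}$ put $x_S:=x+\sum_{j\in S}e_{ij}$. If $S$ is non
empty, let $S^-$ be $S$ without its largest element. By \eqref{one step} and
translation invariance, the event
\[
\val\,\Phi(x_{S^-})\geq c_{k-|S|+1}\;,\qquad\val\,\Phi(x_S)<c_{k-|S|}
\]
has probability $\leq 2\eta$. Suppose that $\Phi(x)=0$ and that none of these
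events occurs. By induction on $|S|$, we get $\val\,\Phi(x_S)\geq k+1$ for all
$S$. But $\Delta_{e_{i1}}\cdots\Delta_{e_{ik}}\Phi(x)$ has valuation exactly
$k$, by \eqref{differences} and \ref{frame}-$(1)$. This is a contradiction.
Hence $\mathrm{Prob}(\Phi=0)\leq 2^{k+1}\eta=\varepsilon$.

\subsubsection{\textbf{Proof that $(A_{J-1})$ implies $(A_J)$}}
The constant
\[
B(u_1,\ldots,u_J):=\Delta_{u_1}\cdots\Delta_{u_J}R
\]
is a symmetric $J$-linear form. If $N_J$ is large enough, Ramsey's theorem gives
$(k+1)N_{J-1}$ rows on which $B(e_{i_1j_1},\ldots,e_{i_Jj_J})\bmod\pi^m$ depends
only on $j_1,\ldots,j_J$ and on the inequalities and equalities between
$i_1,\ldots,i_J$. Number these rows as in Lemma \ref{merge}, and put
\[
e'_{sj}:=e_{i(s,0),j}-e_{i(s,j),j}.
\]
Then
\begin{equation}\label{killed}
B(e'_{s_1j_1},\ldots,e'_{s_Jj_J})\equiv 0\pmod{\pi^m},
\quad\textrm{if some $s_l$ occurs exactly once.}
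\end{equation}
To see this, expand the other $J-1$ arguments. The rows $i(s_l,0)$ and
$i(s_l,j_l)$ have the same position with respect to all the rows which appear,
so the terms cancel in pairs.

Fix $u\in Z_{N_J}$, and substitute $x=u+\sum x'_{sj}e'_{sj}$, with
$x'\in Z_{N_{J-1}}$. Then $\Phi$ becomes the function attached to a new point of
$W$ and to the frame of Lemma \ref{merge}. The function $\Psi$ remains steep,
because different new rows involve disjoint sets of old rows. The polynomial $R$
becomes $\sum_{|\alpha|\leq J}b_\alpha\binom{x'}{\alpha}$, with
$b_\alpha\in\pi^{|\alpha|}\O$. For $|\alpha|=J$, the coefficient $b_\alpha$ is a
value of $B$ on the vectors $e'_{sj}$. By \eqref{killed}, each term with
$|\alpha|=J$ is either zero modulo $\pi^m$ or steep. The other terms form a
regular polynomial of degree $\leq J-1$.

Thus $(A_{J-1})$ applies for every $u$. If $u$ and $x'$ are uniform, so is $x$,
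and $(A_J)$ follows by averaging over $u$. \fin

\section{\textbf{Descent by logarithmic differentials}}\label{s:desc}

Let $E/K$ be an elliptic curve, with invariant $j\notin\Fq$. We denote by
$\deg_sj$ the separable degree of $j:\mathbb{P}^1\to\mathbb{P}^1$. Let $\nu$ be
the number of points of $\mathbb{P}^1(\overline{\mathbb{F}}_q)$ which are equal
to $\infty$ or at which $E$ has bad reduction.

\begin{hypothesis}\label{hyp}
From now on $p\geq 5$, and
\begin{enumerate}
\item[(a)] $j(\infty)$ is not a supersingular invariant (it may be $\infty$);
\item[(b)] $p\cdot\deg_sj>12(\nu-2)$.
\end{enumerate}
\end{hypothesis}

If $j\in K^p$, then $E$ is the Frobenius twist of a curve over $K$, which is
isogenous to it and satisfies the same hypothesis. \emph{So we may and do
assume $j\notin K^p$.} Then $\deg_sj=\deg j$.

In this section $F$ is a finite separable extension of $K$ or of some $K_v$. We
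have
\begin{equation}\label{no torsion}
E(F^s)[p]=0 .
\end{equation}
Indeed a point of order $p$ would define an \'etale isogeny whose dual is a
Frobenius, and $j$ would be a $p$-th power in $F^s$.

\subsection{The differential attached to a point}
Fix an equation $Y^2=X^3+a_4X+a_6$ of $E$, with discriminant $D$ and Hasse
invariant $A$. Let $E'$ be the curve $Y^2=X^3+a_4^pX+a_6^p$. We have the
Frobenius $\Fr:E\to E'$ and the \'etale isogeny $V:E'\to E$, with
$V\circ\Fr=p$. Fix a generator $T\in E'(K^s)$ of $\ker V$, and define
$\epsilon:G_K\to\Fp^\times$ by $\sigma T=\epsilon(\sigma)T$.

Let $\D(F^s)\subset\Omega_{F^s}$ be the group of logarithmic forms. We endow it
with the twisted action
\[
\sigma*\omega:=\epsilon(\sigma)^{-1}\sigma\omega .
\]
The curve $E'$ and its invariant differential $\omega'=dX/Y$ are defined over
$K^p$. Hence $y\mapsto y^*\omega'=dX(y)/Y(y)$ is a homomorphism
$E'(F^s)\to\Omega_{F^s}$. Its kernel consists of the points whose coordinates
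are $p$-th powers, that is $\Fr\,E(F^s)$.

\begin{lemma}\label{lambda}
There exists $\alpha\in K^s$, with $\alpha^{p-1}=A^p$, such that
$\lambda(y):=\alpha\cdot y^*\omega'$ defines a $G_F$-equivariant map
$\lambda:E'(F^s)\to\D(F^s)$. The form $\kappa:=\lambda(T)$ is non zero.
\end{lemma}
\dem Let $g_T$ be the function on $E'_{K^s}$ with divisor $p(T)-p(O)$,
normalized so that $(X/Y)^pg_T$ takes the value $1$ at $O$. The absolute
differential $dg_T/g_T$ is regular. Hence it equals $\alpha\omega'+\gamma\,dt$,
with $\alpha,\gamma\in K^s$. Pulling back by the origin gives $\gamma=0$.
Pulling back by $y\neq O,T$ gives
\begin{equation}\label{gT}
\lambda(y)=d\log g_T(y).
\end{equation}
By additivity, all the forms $\lambda(y)$ are logarithmic. We have
$\alpha\neq 0$, since otherwise $g_T$ would be a $p$-th power over
$\overline K$, and $(T)-(O)$ would be principal. The form $\alpha\omega'$ is
fixed by the Cartier operator of $E'_{\overline K}$, so $\alpha^{p-1}$ is the
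Hasse invariant $A^p$ of $E'$. For $a\in\Fp^\times$, the quotient $g_{aT}/g_T^a$
is a constant times a $p$-th power. Hence $\sigma\alpha=\epsilon(\sigma)\alpha$,
which gives the equivariance. Finally $T\notin\Fr\,E(K^s)$, by
\eqref{no torsion}. \fin

\begin{definition}
We put $\M(F^s):=\D(F^s)/\Fp\kappa$. Then $Vy\mapsto\lambda(y)$ defines an
equivariant injection
\[
\delta:E(F^s)/pE(F^s)\longrightarrow\M(F^s).
\]
For $s,w\in\D(F^s)$ we put
\[
\langle s,w\rangle:=\frac{s\cdot w}{\kappa}\in\Omega_{F^s},\qquad
\xi(s,w):=(1-\C)\langle s,w\rangle .
\]
\end{definition}

Since $\sigma\kappa=\epsilon(\sigma)^2\kappa$, we have
$\sigma\langle s,w\rangle=\langle\sigma*s,\sigma*w\rangle$. Since
$\langle\kappa,w\rangle=w$ is logarithmic, $\xi$ factors through a symmetric
pairing on $\M(F^s)$. On $G_F$-invariant classes it takes values in $\Omega_F$.

\begin{lemma}\label{isotropy}
For all $x,x'\in E(F)$, we have $\xi(\delta x,\delta x')\in(1-\C)\Omega_F$.
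\end{lemma}
\dem As $p$ is odd, we can suppose $x=x'\neq O$. Let $\psi\in K[X]$ be the
function on $E'$ with divisor $\sum_{T'\in\ker V}(T')-p(O)$. For
$y\notin\ker V$, put $\rho(y):=d\log\psi(y)$. The function
$\psi(y)/\psi(y-T)$ is a constant multiple of $g_T$. By \eqref{gT},
\[
\rho(y)-\rho(y-T)=\lambda(y)+\gamma,
\]
where $\gamma$ does not depend on $y$. Replace $y$ by $T-y$ and add the two
equations. Since $\psi$ is even, we find $\kappa+2\gamma=0$. Therefore
\[
\langle\lambda(y),\lambda(y)\rangle-2\rho(y)
\]
is invariant under $y\mapsto y-T$. If $Vy=x$, this form is then fixed by $G_F$.
Its image under $1-\C$ is $\xi(\delta x,\delta x)$. \fin

\subsection{Local conditions}\label{local}
Choose a finite set $\Sigma$ of finite places, containing $t=0$, outside of
which our equation is integral, $D$ and $A$ are units, and $\kappa$ has no zero
or pole. Let $R\subset K^s$ be the union of the finite \'etale extensions of the
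ring of functions regular outside $\Sigma\cup\{\infty\}$. Let $\Pi$ be its
Galois group. We define $\D(R)\subset R\,dt$ and $\M(R)$ as above, and write
$\D_v$, $\M_v$ for $\D(K_v^s)$, $\M(K_v^s)$.

Call $v\in\Sigma$ \emph{special} if $E$ has split multiplicative reduction at
$v$ and $p\,|\,\ord_v(j)$. We fix a set $\Sigma_0$ of special places, and we
define a subspace $S_v\subseteq\M_v^{G_v}$ by
\[
S_v:=\delta E(K_v)\quad(v\in\Sigma-\Sigma_0),\qquad
S_v:=\bigl(\delta E^0(K_v^{\mathrm{unr}})\bigr)^{G_v}\quad(v\in\Sigma_0).
\]
Here $E^0$ denotes the points on the identity component of the N\'eron model.

\begin{lemma}\label{Sv}
Let $v\in\Sigma$. Then
\begin{enumerate}
\item $\inv\,\xi(s,w)=0$, for all $s,w\in S_v$;
\item $S_v$ is commensurable with the image of $\D_v^{G_v}$ in $\M_v$.
\end{enumerate}
\end{lemma}
\dem $(1)$ For $v\notin\Sigma_0$ this is Lemma \ref{isotropy}. Let
$v\in\Sigma_0$, and let $q_v$ be the Tate parameter. Then $V$ is the projection
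$\mathbb{G}_m/q_v^{p\mathbb{Z}}\to\mathbb{G}_m/q_v^{\mathbb{Z}}$. We have
$\lambda(u)=c\,du/u$, where the constant $c$ is a $p$-th power, and $c\in\Fp$
because $\lambda(u)$ is logarithmic. So $s$ and $w$ are represented by regular
forms over $K_v^{\mathrm{unr}}$. The form $\kappa$ is also regular, since
$p\,|\,\ord_v(q_v)$. Hence Frobenius changes $\langle s,w\rangle$ by a regular
form. The residue $\rho$ of $\langle s,w\rangle$ therefore lies in the residue
field of $K_v$, and $\rho-\rho^{1/p}$ has trace zero.

$(2)$ In both cases $S_v$ has finite index in
$(\delta E(K_v^{\mathrm{unr}}))^{G_v}$, because the component group and
$H^1(K_v^{\mathrm{unr}}/K_v,E)$ are finite (\cite[I.3.8]{Mi}). As $V$ is
\'etale, $VE'(K_v)$ has finite index in $E(K_v)$. It remains to show that
$\lambda E'(K_v)$ has finite index in $\D_v^{G_v}$.

The elements of $\D_v^{G_v}$ are the forms $\alpha\omega$, with
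$\omega\in\Omega_{K_v}$ and $\C\omega=A\omega$. Write
$\omega=(c\,t_v^l+\cdots)\,dt_v/t_v$, with $c\neq 0$ and $t_v$ a uniformizer.
The integer $l$ is bounded below, since $\alpha\omega$ is logarithmic. If
$p\,|\,l$, then $l/p=l+\ord_v(A)$. So $p\nmid l$ as soon as $l$ is large. In
that case the leading term of $\omega$ is that of $y^*\omega'$, for a point $y$
of the formal group whose parameter has order $l$. By successive
approximations, $\alpha\omega\in\lambda E'(K_v)$. \fin

\subsection{Selmer groups}
Let $\PP_\Sigma\subset\PP$ be the subspace, of finite codimension, formed by
the $h$ such that $\chi_h$ is trivial on $G_v$ for all $v\in\Sigma$.
Equivalently, $h(v)$ has absolute trace zero for all $v\in\Sigma$.

\begin{definition}\label{Sel}
Let $W\subset\PP_\Sigma$ be a finite subspace, and let $L=K_W$. We denote by
$\Sel(W)$ the space of forms $s\in\D(R)$ such that
\begin{enumerate}
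\item $\sigma*s-s\in\Fp\kappa$, for all $\sigma\in G_L$;
\item $\sigma*s=s$, for all $\sigma\in G_L\cap G_\infty$;
\item the class of $\sigma*s$ lies in $S_v$, for all $\sigma\in G_K$ and all
$v\in\Sigma$.
\end{enumerate}
The group $G_\infty$ acts on $\Sel(W)$ through $G_W$. We denote by $X_W$ the
dual $\Fp[G_W]$-module.
\end{definition}

If $W\subseteq W'$, then $\Sel(W)$ is the subspace of $\Sel(W')$ fixed by
$\mathrm{Gal}(K_{W'}/K_W)$, because $\infty$ is totally ramified. Hence
\begin{equation}\label{control}
X_W=X_{W'}\otimes_{\Fp[G_{W'}]}\Fp[G_W].
\end{equation}

\begin{proposition}\label{finite}
There exist integers $b,b'$ such that, for all $W$, a minimal presentation of
$X_W$ has $b$ generators and at most $b'$ relations.
\end{proposition}
\dem For a finite $\Fp[G_W]$-module $N$, let $\mathbf{C}(N)$ be the mapping
fiber of the map of cochain complexes
\[
C(\Pi,\M(R)\otimes N)\oplus C(G_\infty,\D_\infty\otimes N)\oplus
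\bigoplus_{v\in\Sigma}S_v\otimes N\longrightarrow
\bigoplus_{v\in\Sigma\cup\{\infty\}}C(G_v,\M_v\otimes N).
\]
This is an exact functor of $N$, and
$H^0\mathbf{C}(N)=(\Sel(W)\otimes N)^{G_W}$. By embedding $\Fp$ in $\Fp[G_W]$,
we get an injection $H^1(G_W,\Sel(W))\to H^1\mathbf{C}(\Fp)$. The numbers of
generators and of relations of $X_W$ are the dimensions of $H^0$ and $H^1$ of
$G_W$ acting on $\Sel(W)$. The complex $\mathbf{C}(\Fp)$ does not depend on $W$.
So it is enough to show that its $H^0$ and $H^1$ are finite.

The map $1-\C$ is surjective on $R\,dt$ and on $\Omega_{K_v^s}$, because
\[
(1-\C)(z^pt^{p-1}dt)=(z^pt^{p-1}-z)\,dt
\]
and $t$ is a unit. These modules have no higher cohomology. Thus $H^0$ and $H^1$
of $\D$ are the kernel and the cokernel of $1-\C$ on an eigenspace of the
differentials of the tame extension defined by $\epsilon$. It follows that
$H^0(\Pi,\D(R))$, $H^1(\Pi,\D(R))$ and $H^1(G_v,\D_v)$ are finite. By
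Artin-Schreier theory $H^2(\Pi,\Fp\kappa)=0$, so $H^1(\Pi,\M(R))$ is finite too.

It remains to see that the map induced on $H^0$ by the map above has finite
kernel and cokernel. Use Lemma \ref{Sv}-$(2)$ and the sequence
$0\to\Fp\kappa\to\D\to\M\to 0$. Up to finite groups, this kernel and this
cokernel are those of
\[
H^1(\Pi,\Fp\kappa)\longrightarrow
\bigoplus_{v\in\Sigma\cup\{\infty\}}H^1(G_v,\Fp\kappa).
\]
Over the extension defined by $\epsilon$, these are groups of Artin-Schreier
classes. The kernel consists of everywhere unramified classes, so it is finite.
The cokernel is finite by the Riemann-Roch theorem. \fin

\begin{corollary}\label{free}
Let $e\geq 0$. Every infinite subspace of $\PP_\Sigma$ contains a subspace $W$
of dimension $e$ such that $\Sel(W)$ is free of rank $b$ over $\Fp[G_W]$.
\end{corollary}
\dem Take a finite subspace $W'$ of large dimension $N$, and a minimal
presentation of $X_{W'}$. It has at most $bb'$ entries $\sum_gc_g[g]$, all in
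the augmentation ideal. They become zero on the span of $h_1,\ldots,h_e\in W'$
if
\[
\sum_gc_g\,g(h_1)^{l_1}\cdots g(h_e)^{l_e}=0,\qquad 0\leq l_i<p .
\]
These are polynomial equations in $eN$ variables, satisfied by $0$, and the sum
$\theta$ of their degrees is bounded independently of $N$. By Warning's theorem
\cite{Wa} they have at least $p^{eN-\theta}$ solutions. There are only
$O(p^{(e-1)N})$ linearly dependent $e$-tuples. So some solution is independent,
and we conclude by \eqref{control}. \fin

The next lemma is the only place where Hypothesis \ref{hyp}-(b) is used.

\begin{lemma}\label{no invariants}
Let $L=K_W$. If $s\in\D(R)$ is fixed by $G_L$ and satisfies \ref{Sel}-$(3)$,
then $s=0$.
\end{lemma}
\dem The $p$-group $G_W$ acts on the space of these forms. So we can suppose
that $s$ is fixed by $G_K$. Then $s/\alpha\in\Omega_K$, and
\[
\Xi:=(s/\alpha)^{12}\,D^p\in\Omega_K^{\otimes 12}
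\]
does not depend on the Weierstrass equation. Suppose that $\Xi\neq 0$. Under a
tame extension, $\ord_v(\Xi)+12$ is multiplied by the ramification index. Since
$p\geq 5$, the curve $E$ becomes semistable over a tame extension of $K_v$.

Suppose that $v=\infty$, or that $v$ is a pole of $j$. For a minimal semistable
equation, $A$ is a unit (by Hypothesis \ref{hyp}-(a), if $v=\infty$). Then
$\alpha$ is a unit. The logarithmic form $s$ has at most a simple pole. Hence
\[
\ord_v(\Xi)+12\geq p\cdot\max(0,-\ord_v(j)).
\]

At the other places $v\notin\Sigma$, the form $\Xi$ is regular. Let $v\in\Sigma$
have potentially good reduction. Locally $s=\lambda(y)$, with
$Vy\in E(K_v^{\mathrm{unr}})$. For $\sigma$ in the inertia group,
$\sigma y-y\in\ker V\cap\ker\lambda=0$. So $y\in E'(K_v^{\mathrm{unr}})$. Over a
tame extension, $y$ extends to a section of the Frobenius twist of a smooth model
of $E$, and $y^*\omega'$ is regular for that model. Hence
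$\ord_v(\Xi)+12\geq 0$. If the reduction is good, no extension is needed, and
$\ord_v(\Xi)\geq 0$.

Summing over all places, we get $-24\geq p\deg j-12\nu$. This contradicts
Hypothesis \ref{hyp}-(b). \fin

\begin{lemma}\label{monodromy}
The linear map $\mathrm{Sym}^2\,\Sel(W)\to\Omega_{K^s}/\Omega_K$ induced by
$\langle-,-\rangle$ has a kernel of dimension $\leq 1$.
\end{lemma}
\dem Let $L=K_W$, and let $L_1$ be the fixed field of $G_L\cap\ker\epsilon$. For
$s\in\Sel(W)$ and $\sigma\in G_{L_1}$, we have
$\sigma(s/\kappa)=s/\kappa+c_s(\sigma)$, where $c_s:G_{L_1}\to\Fp$ is a
homomorphism. Suppose that $c_s=0$. The average of $s$ over
$\mathrm{Gal}(L_1/L)$ is congruent to $s$ modulo $\kappa$, and it vanishes by
Lemma \ref{no invariants}. So $s\in\Fp\kappa$.

Let $s_1,\ldots,s_l$ be a basis of a complement of $\Sel(W)\cap\Fp\kappa$. The
$c_{s_i}$ are linearly independent. Hence the $\eta_i:=s_i/\kappa$ are
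Artin-Schreier generators of an extension of $L_1$ of degree $p^l$. As $p>2$,
the monomials of degree $\leq 2$ in the $\eta_i$ are linearly independent over
$L_1$. Now $\langle s_i,s_{i'}\rangle=\eta_i\eta_{i'}\kappa$,
$\langle s_i,\kappa\rangle=\eta_i\kappa$, and $\Omega_K\subset L_1\kappa$. So
the kernel is contained in the line spanned by the square of $\kappa$. \fin

\section{\textbf{Non-vanishing of wild twists}}

\subsection{Summary of the results}\label{summary}

\begin{theorem}[Main Theorem]\label{main}
Let $E/\Fq(t)$ be a non-isotrivial elliptic curve satisfying Hypothesis
\ref{hyp}. Let $n\geq 1$ and $\varepsilon>0$. There exists $d_0$ with the
following property. For all $d\geq d_0$, and for all characters
$\chi_0:G_K\to\mu_{p^n}$ unramified outside $\infty$,
\[
\#\{f\in\Fq[t]\;|\;\deg f\leq d,\;\;L(E,\chi_0\chi_f,1)=0\}
\leq\varepsilon\,q^{d+1}.
\]
\end{theorem}

It results from Theorem \ref{zeros} and from the two following statements. The
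first one concerns only characteristic $p$.

\begin{theorem}\label{fitting}
For every choice of $\Sigma_0$, every subspace $\PP'\subseteq\PP_\Sigma$ of
finite codimension contains a finite subspace $W'$ such that
\[
\Fitt(X_{W'})\not\subset I^{3b+1},
\]
where $I$ is the augmentation ideal of $\Fp[G_{W'}]$.
\end{theorem}

\begin{proposition}\label{lift}
Let $\chi_0$ be as in Theorem \ref{main}, and let $F_0$ be the fixed field of
its kernel. Take for $\Sigma_0$ the set of special places $v$ such that
$\chi_0|_{G_v}\neq 1$. Let $W\subset\PP_\Sigma$ be a finite subspace with
$F_0\cap K_W=K$. Then every element of $\Fitt(X_W)$ lifts to an element
$\mu\in\O[G_W]$ such that, for $h\in W$,
\[
\widehat\mu(h)\neq 0\quad\Longrightarrow\quad L(E,\chi_0\chi_h,1)\neq 0 .
\]
\end{proposition}

To pass from Selmer groups to $L$-functions we use the following result.

\begin{theorem}[\protect{\cite{KT}}]\label{KT}
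Let $B$ be an abelian variety over a global function field of characteristic
$p$. If the $p$-primary part of its Tate-Shafarevich group is finite, then the
whole group is finite, and the conjecture of Birch and Swinnerton-Dyer holds for
$B$. In particular, if the $p^\infty$-Selmer group of $B$ is finite, then
$L(B,1)\neq 0$. \fin
\end{theorem}

\subsection{Proofs}\label{proofs}

\subsubsection{\textbf{The height pairing}}
Let $W\subset\PP_\Sigma$ be finite. Put $L=K_W$ and $H=G_W$. Let $L_\infty$ be
the completion of $L$ at its unique place over $\infty$, whose residue field is
$\Fq$. For $s,w\in\Sel(W)$, we have $\langle s,w\rangle\in\Omega_{L_\infty}$ and
$\xi(s,w)\in\Omega_L$.

\begin{lemma}
There exists $\xi_0(s,w)\in\Omega_L$, regular outside $\Sigma\cup\{\infty\}$,
such that $(1-\C)\xi_0(s,w)=\xi(s,w)$.
\end{lemma}
\dem The form $\xi:=\xi(s,w)$ is regular outside $\Sigma\cup\{\infty\}$. The
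equation has a local solution at each place over $\Sigma$, by Lemma
\ref{Sv}-$(1)$, and at $\infty$, namely $\langle s,w\rangle$. Let $\rho\in\Fq$
be the sum of the traces to $\Fq$ of the residues of these solutions. The
residue theorem for $\xi$ gives $\rho=\rho^{1/p}$, so $\rho\in\Fp$. By adding a
logarithmic form to the solution at $\infty$, we can suppose $\rho=0$. Then
there exists $\xi'\in\Omega_L$ with these principal parts and no other poles.
The form $\xi-(1-\C)\xi'$ is everywhere regular, and we conclude by \ref{AS}.
\fin

\begin{definition}
The form $\omega(s,w):=\langle s,w\rangle-\xi_0(s,w)\in\Omega_{L_\infty}$ is
logarithmic. For $h\in\PP_\Sigma$ we put
\[
\beta_h(s,w):=\inv_\infty\bigl(h\cdot\omega(s,w)\bigr)\in\Fp .
\]
\end{definition}

Two choices of $\xi_0$ differ by a logarithmic form $du/u\in\Omega_L$, regular
outside $\Sigma\cup\{\infty\}$. At a place over $v\in\Sigma$, the invariant of
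$h\,du/u$ is a multiple of the trace of $h(v)$, which is zero. So its invariant
at $\infty$ is zero too. Hence $\beta_h$ is well defined. It is a symmetric,
$H$-invariant bilinear form on $\Sel(W)$, and it is linear in $h$. By
\eqref{zomega}, $\beta_h=0$ for $h\in W$.

\begin{lemma}[Reciprocity]\label{green}
Let $h_1,\ldots,h_l\in\PP_\Sigma$ be linearly independent modulo $W$. Let
$W':=W\oplus\bigoplus_i\Fp h_i$, and let $\tau_1,\ldots,\tau_l$ be the dual basis
of $\mathrm{Gal}(K_{W'}/L)$. Let $x\in\Sel(W')$ be such that
$s_i:=(\tau_i-1)x\in\Sel(W)$ for all $i$. Then
\[
\sum_i\beta_{h_i}(s_i,w)=0,\qquad\textrm{for all }w\in\Sel(W).
\]
\end{lemma}
\dem Let $z_i^p-z_i=h_i$, and put
\[
\theta:=\langle x,w\rangle-\sum_iz_i\,\xi_0(s_i,w)\in R\,dt .
\]
The form $(1-\C)\theta$ is defined over $K_{W'}$, and $\theta$ is defined over
the completion of $K_{W'}$ at $\infty$. In this completion
$\tau_i\theta-\theta=\omega(s_i,w)$, which is killed by $1-\C$. Therefore
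$(1-\C)\theta\in\Omega_L$.

This form is regular outside $\Sigma\cup\{\infty\}$. The places of $\Sigma$
split in $K_{W'}$, so the $z_i$ are locally rational there. By Lemma
\ref{Sv}-$(1)$, the invariants of $(1-\C)\theta$ over $\Sigma$ vanish. Hence its
invariant at $\infty$ vanishes.

On the other hand, $\theta-\sum_iz_i\,\omega(s_i,w)$ is fixed by all the
$\tau_i$, so it lies in $\Omega_{L_\infty}$. By \eqref{zomega},
\[
0=\inv_\infty\bigl((1-\C)\theta\bigr)
=\sum_i\inv_\infty\,\C\bigl(h_i\,\omega(s_i,w)\bigr)
=\sum_i\beta_{h_i}(s_i,w).\quad\Box
\]

\begin{lemma}\label{generic}
Suppose that $\Sel(W)$ is free over $\Fp[H]$. Let $\PP'\subseteq\PP_\Sigma$ have
codimension $c$ in $\PP$. Then $\{\beta_h\;|\;h\in\PP'\}$ has codimension
$\leq c+2$ in the space of all symmetric $H$-invariant bilinear forms on
$\Sel(W)$.
\end{lemma}
\dem The dual of this space of forms is the space of coinvariants $Q_H$, where
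$Q:=\mathrm{Sym}^2\,\Sel(W)$. As $p$ is odd, $Q$ is free over $\Fp[H]$. So the
norm $N_H:Q_H\to Q$ is injective. By Lemma \ref{monodromy}, the map
\begin{equation}\label{norm map}
Q_H\longrightarrow\Omega_{K_\infty}/\Omega_K,\qquad
\theta\longmapsto\langle N_H\theta\rangle,
\end{equation}
has a kernel of dimension $\leq 1$.

Let $\mathcal{N}$ be the space of logarithmic forms $\omega$ of $K_\infty$ such
that $\inv(h\omega)=0$ for all $h\in\PP'$. A logarithmic form can be written
$\sum_{i\geq 0}c_it^{-i}\,dt/t$, with $c_{pi}=c_i^p$. If it is orthogonal to the
whole of $\PP$, it therefore lies in $\Fp\,dt/t$. Hence
$\dim\mathcal{N}\leq c+1$.

Choose $\xi_0$ to be symmetric and bilinear. For $\theta\in Q$, we have
$\beta_h(\theta)=\inv(h\cdot\Tr\,\omega(\theta))$, where $\Tr$ is the trace from
$L_\infty$ to $K_\infty$. The form $\Tr\,\omega(\theta)$ is logarithmic, and it
is congruent to $\langle N_H\theta\rangle$ modulo $\Omega_K$. So
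\eqref{norm map} sends the common kernel of the $\beta_h$, $h\in\PP'$, into the
image of $\mathcal{N}$. This common kernel has then dimension $\leq c+2$. \fin

\subsubsection{\textbf{Proof of Theorem \ref{fitting}}}
If $b=0$ there is nothing to prove. Let $c$ be the codimension of $\PP'$ in
$\PP$. By Corollary \ref{free}, we can choose $W\subset\PP'$, of dimension
$b(c+3)$, such that $\Sel(W)$ has a basis $w_1,\ldots,w_b$ over $\Fp[H]$, where
$H=G_W$.

\emph{Step 1: choice of $W'$.} To a symmetric $H$-invariant form $\beta$ we
attach
\[
\beta^H(s,w):=\sum_{\sigma\in H}\beta(\sigma^{-1}s,w)\,\sigma\in\Fp[H],
\]
which is $\Fp[H]$-linear in $s$. The matrices $(\beta^H(w_i,w_l))_{i,l}$ so
obtained are exactly the matrices which are hermitian for
$\sigma\mapsto\sigma^{-1}$. Let $\sigma_{il}$, $1\leq i\leq b$,
$1\leq l\leq c+3$, be a basis of $H$. By Lemma \ref{generic}, for each $i$ there
exist a non zero combination
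\[
u_i=\sum_la_{il}\,(\sigma_{il}+\sigma_{il}^{-1}-2),\qquad a_{il}\in\Fp,
\]
and an element $h_i\in\PP'$, such that the matrix of $\beta_{h_i}^H$ has the
entry $u_i$ in position $(i,i)$, and $0$ elsewhere.

The ring $\Fp[H]$ is a polynomial ring in the variables $\sigma_{il}-1$,
truncated at the $p$-th powers. The leading terms of the $u_i$ are quadratic
forms in disjoint sets of variables. Hence $u_1\cdots u_b$ has a non zero term
of degree $2b$.

The forms $\beta_{h_i}$ are linearly independent, so the $h_i$ are linearly
independent modulo $W$. We define $W'$ and the $\tau_i$ as in Lemma
\ref{green}. Put $P:=\Fp[G_{W'}]$ and $x_i:=\tau_i-1$. Thus
\[
P=\Fp[H][x_1,\ldots,x_b]/(x_1^p,\ldots,x_b^p).
\]
Let $J:=(x_1,\ldots,x_b)$ and $\mathbf{n}:=(x_1\cdots x_b)^{p-1}$.

\emph{Step 2: relations.} The ring $P$ is self-injective. Hence the map sending
$w_i$ to $\mathbf{n}\,\mathbf{e}_i\in P^b$, where $(\mathbf{e}_i)$ is the
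standard basis, extends to a $P$-linear map $\Sel(W')\to P^b$. This map is
injective on the socle, so it is injective. Let $\mathcal{R}\subset P^b$ be the
orthogonal of $\Sel(W')$ for the standard $P$-bilinear form. Then
$X_{W'}\cong P^b/\mathcal{R}$.

Let $y=(y_1,\ldots,y_b)\in\Sel(W')$ be killed by $J^2$. Then $x_iy\in\Sel(W)$.
Write $x_iy=\sum_ls_{il}w_l$, with $s_{il}\in\Fp[H]$, so that
$x_iy_l=\mathbf{n}s_{il}$. Lemma \ref{green}, applied to all the $H$-translates
of $y$, gives
\[
0=\sum_i\beta_{h_i}^H(x_iy,w_l)=s_{ll}\,u_l .
\]
Hence $x_lu_ly_l=0$. In other words, $x_lu_l\,\mathbf{e}_l$ is orthogonal to the
intersection of $\Sel(W')$ with the $J^2$-torsion of $P^b$. By duality it
belongs to $\mathcal{R}+J^2P^b$.

\emph{Step 3: the determinant.} We have found $b$ vectors of $\mathcal{R}$ whose
determinant is congruent to
\[
x_1\cdots x_b\cdot u_1\cdots u_b\pmod{J^{b+1}}.
\]
This determinant lies in $\Fitt(X_{W'})$, and it has a non zero term of degree
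$3b$. \fin

\subsubsection{\textbf{Proof of Proposition \ref{lift}}}
Put $L:=K_W$, $F:=F_0L$, and $\Gamma:=\mathrm{Gal}(F/L)$. Then
$\mathrm{Gal}(F/K)=\Gamma\times G_W$. Let $\mathcal{S}$ be the inverse limit of
the $p^l$-Selmer groups of $E/F$, defined with flat cohomology. By
\eqref{no torsion}, $\mathcal{S}$ is a free $\Zp$-module of finite rank, and
\[
\mathcal{S}/p\mathcal{S}\subseteq H^1(F,E[p])=\bigl(E(K^s)/pE(K^s)\bigr)^{G_F}.
\]
At each place $w$ of $F$, an element $x\in\mathcal{S}$ has a component $x_w$ in
the pro-$p$ part of $E(F_w)$.

Let $\widehat E\subset E(K_\infty^s)$ be the group of points which reduce to the
origin on a semistable model, and define $\widehat E'$ in the same way. By
Hypothesis \ref{hyp}-(a), $V:\widehat E'\to\widehat E$ is bijective. Let
$\mathcal{S}_0\subseteq\mathcal{S}$ be the subgroup of finite index defined by
$x_w\in\widehat E$ for all $w\,|\,\infty$. Let
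$\Lambda\subseteq\mathcal{S}_0\otimes\O$ be the submodule on which $\Gamma$ acts
by $\chi_0$. It is saturated, and $\chi_0\equiv 1\pmod\m$. Hence
\[
\Lambda/\m\Lambda\subseteq(\mathcal{S}_0/p\mathcal{S}_0)^\Gamma .
\]

\emph{Step 1: a map $\Lambda/\m\Lambda\to\Sel(W)$.} Let $x\in\mathcal{S}_0$
represent an element of $\Lambda/\m\Lambda$. Let $x_\infty\in\widehat E$ be its
component at the place defined by $K^s\subset K_\infty^s$, and put
$s:=\lambda(V^{-1}x_\infty)$. The form $s$ represents the class
$\delta x\in\M(K^s)$, so it lies in $\D(K^s)$. At a finite place outside
$\Sigma$, this class comes from an unramified point, and $V$ is \'etale. So
$s\in\D(R)$. The conditions $(1)$ and $(2)$ of Definition \ref{Sel} follow from
the invariance under $\Gamma$.

Since $\Lambda$ is stable under $G_K$, it is enough to check $(3)$ for
$\sigma=1$. Let $v\in\Sigma$, and let $F_v/K_v$ be the completion of $F$, an
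unramified $p$-extension. If $\chi_0|_{G_v}=1$, then $F_v=K_v$, and there is
nothing to prove. If $v$ is not special, the group $E(F_v)/E^0(F_v)$ has order
prime to $p$. Then $H^1(F_v/K_v,E(F_v))=0$ by Lang's theorem, and every
invariant class of $E(F_v)/pE(F_v)$ comes from $E(K_v)$.

Finally let $v\in\Sigma_0$. The component group is $\mathbb{Z}/l\mathbb{Z}$,
with $p\,|\,l$, and $G_v$ acts trivially on it. The image of $\Lambda$ in
$\O/l\O$ is killed by $\chi_0(\mathrm{Frob}_v)-1$, which is non zero and has
valuation less than that of $p$. So this image lies in $\m/l\O$. Hence $x_v$ is
congruent modulo $p$ to a point of $E^0(F_v)$. This proves $(3)$.

\emph{Step 2: injectivity.} Suppose that $s=0$. Then $\delta x=0$, so $x=px'$
with $x'\in\mathcal{S}$. Moreover $V^{-1}x_\infty=\Fr(y)$ for some point $y$,
which necessarily lies in $\widehat E$. Then $py=x_\infty$, and $x'_\infty=y$ by
\eqref{no torsion}. For $\gamma\in\Gamma$ we have
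$\gamma x'-x'\in\mathcal{S}_0$, and $\Gamma$ acts transitively on the places of
$F$ over $\infty$. Hence $x'\in\mathcal{S}_0$.

\emph{Step 3: conclusion.} The injection just constructed is
$G_W$-equivariant. If $\Lambda^*:=\mathrm{Hom}_\O(\Lambda,\O)$, then
$\Lambda^*/\m\Lambda^*$ is a quotient of $X_W$. So every element of
$\Fitt(X_W)$ lifts to some $\mu\in\Fitt_{\O[G_W]}(\Lambda^*)$. This $\mu$ kills
$\Lambda^*$, hence $\Lambda$.

Suppose that $\widehat\mu(h)\neq 0$. Then $\chi:=\chi_0\chi_h$ does not occur in
$\mathcal{S}\otimes\overline{\mathbb{Q}}_p$. Neither does $\chi^a$, for
$p\nmid a$, since these characters are conjugate over $\mathbb{Q}_p$. Let
$E_\chi$ be the corresponding isogeny factor of the Weil restriction of $E_F$ to
$K$ (cf. \cite{MRS}). Its $p^\infty$-Selmer group is finite, and its
$L$-function is the product of the $L$-functions of $E$ twisted by the
conjugates of $\chi$. Since $E$ is non-isotrivial, these factors have no poles.
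By Theorem \ref{KT}, $L(E,\chi,1)\neq 0$. \fin

\subsubsection{\textbf{Proof of Theorem \ref{main}}}
There are finitely many choices of $\Sigma_0$. Let $b_0$ bound the numbers $b$
and $b'$ for all of them. Let $r$ be such that Theorem \ref{zeros} holds for all
$k\leq 3b_0$. Put $r':=1+2^{b_0}(3b_0+1)\,r$.

The $r'$-tuples of linear forms on $\PP_\Sigma$ form a profinite set. For each
$\Sigma_0$, Theorem \ref{fitting} covers it by open subsets, each consisting of
the tuples which vanish on a given finite subspace $W'$ with
$\Fitt(X_{W'})\not\subset I^{3b_0+1}$. By compactness, finitely many $W'$ are
enough. Let $d_0$ bound the degrees of their elements. Denote by
$\PP_{\Sigma,d}$ the part of $\PP_\Sigma$ of degree $\leq d$. Then, for
$d\geq d_0$ and for all $\Sigma_0$,
\begin{equation}\label{uniform}
\begin{array}{l}
\textrm{every subspace of codimension $\leq r'$ of $\PP_{\Sigma,d}$ contains}\\
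\textrm{a subspace $W'$ such that }\Fitt(X_{W'})\not\subset I^{3b_0+1}.
\end{array}
\end{equation}

Fix $d\geq d_0$ and $\chi_0$. If $\chi_0^p=1$, let $W:=\PP_{\Sigma,d}$.
Otherwise, all the groups $\langle\chi_0\chi_f\rangle$ have the same subgroup of
order $p$. We then choose $W\subseteq\PP_{\Sigma,d}$, of codimension $\leq 1$,
whose group of characters does not contain this subgroup.

It is enough to prove the bound on each coset of $W$ in the space of polynomials
of degree $\leq d$. Such a coset gives the characters $\chi_1\chi_h$, $h\in W$,
for some $\chi_1$. We take $\chi_1=1$ if the trivial character is among them. In
all cases the field defined by $\chi_1$ is linearly disjoint from $K_W$. Let
$\Sigma_0$ be attached to $\chi_1$ as in Proposition \ref{lift}.

By Proposition \ref{finite}, the ideal $\Fitt(X_W)$ is generated by at most
$2^{b_0}$ minors. Suppose that each moment of order $\leq 3b_0$ of each of these
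minors vanishes on a subspace of $W$ of codimension $\leq r$. The intersection
of these subspaces has codimension $\leq r'$ in $\PP_{\Sigma,d}$. By
\ref{moments} and \eqref{control}, this contradicts \eqref{uniform}.

So one of the minors has a moment of order $\leq 3b_0$ which vanishes on no
subspace of codimension $\leq r$. Let $\mu$ be its lifting given by Proposition
\ref{lift}. By Theorem \ref{zeros}, we have $\widehat\mu(h)\neq 0$, and hence
$L(E,\chi_1\chi_h,1)\neq 0$, for all but at most $\varepsilon\cdot\#W$ elements
$h\in W$. \fin

\section{\textbf{Applications}}\label{s:app}

\subsection{Ranks in abelian $p$-extensions}
Let $G$ be a finite abelian $p$-group. Let $\mathcal{H}_d(G)$ be the finite
group of homomorphisms $\rho:G_K\to G$, unramified outside $\infty$, all of
whose characters have Swan conductor $\leq d$. Let $K_\rho$ be the fixed field
of $\ker\rho$.

\begin{corollary}\label{ranks}
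Let $E$ be as in Theorem \ref{main}. The proportion of
$\rho\in\mathcal{H}_d(G)$ such that
\[
\ord_{s=1}L(E/K_\rho,s)=\ord_{s=1}L(E/K,s)\quad\textrm{and}\quad
\mathrm{rank}\,E(K_\rho)=\mathrm{rank}\,E(K)
\]
tends to $1$ as $d\to\infty$.
\end{corollary}
\dem Let $p^n$ be the exponent of $G$, and let $\theta\neq 1$ be a character of
$G$. Choose $g\in G$ with $\theta(g)=\zeta$. The Witt vector $(f,0,\ldots,0)$ of
length $n$ defines a homomorphism $G_K\to\mathbb{Z}/p^n\mathbb{Z}$, of Swan
conductor $\leq p^{n-1}\deg f$. Its composite with $1\mapsto g$ and with
$\theta$ is $\chi_f$. So the image of the homomorphism
$\rho\mapsto\theta\circ\rho$ is a union of cosets of
$\{\chi_f\;|\;\deg f\leq d/p^{n-1}\}$. By Theorem \ref{main},
$L(E,\theta\circ\rho,1)\neq 0$ for a proportion of the $\rho$ which tends to
$1$. This gives the first equality. The second follows from Tate's inequality
between rank and order of vanishing \cite{Ta}, applied to the varieties
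$E_{\theta\circ\rho}$. \fin

\subsection{Examples}

\begin{corollary}
Let $p\geq 13$. Let $E/\Fq(t)$ be non-isotrivial and semistable at the finite
places, and suppose that $j(\infty)$ is not supersingular. Then
$L(E,\chi_f,1)\neq 0$ and $\mathrm{rank}\,E(K_f)=\mathrm{rank}\,E(K)$, for a set
of polynomials $f$ of density one.
\end{corollary}
\dem Every finite point of bad reduction is a pole of $j$. Hence
$\nu\leq\deg_sj+1$, and Hypothesis \ref{hyp}-(b) holds. \fin

\begin{example}
Let $E$ be the Legendre curve $Y^2=X(X-1)(X-t)$, with $p\geq 5$. Here
$j(\infty)=\infty$, $\deg_sj=6$ and $\nu=3$, so Theorem \ref{main} applies. The
conductor has degree $4$, so $L(E/K,s)=1$. Hence, for $100\%$ of the polynomials
$f$, the Legendre curve has only finitely many points over the function field of
$z^p-z=f(t)$.
\end{example}

\begin{remark}\label{limits}
Hypothesis \ref{hyp}-(a) is essential to the method. Without it $V$ is not
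bijective on the formal group at $\infty$, and we have no embedding of
$\Lambda/\m\Lambda$ in a Selmer group whose dual has a bounded presentation. We
expect Hypothesis \ref{hyp}-(b) to be unnecessary, but we have not removed it.
It can be replaced by the conclusion of Lemma \ref{no invariants} for $W=0$ and
all $\Sigma_0$. Finally, the bounds coming from Ramsey's theorem are very poor.
\end{remark}

\end{document}
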